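\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}_s}
\newcommand{\ep}{\epsilon}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\detp}{{\det}^{+}}

\title[Yield stress in and above the critical dimension]{The yield stress of the Peierls--Nabarro model with random phases in and above the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a lattice Peierls--Nabarro equation in dimension $N$, with an anisotropic operator of order $2s$, a periodic potential $\kappa W$ and independent random phases.

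For $N\ge 4s$ and small $\kappa$, we prove that the yield stress lies between $\exp(-C\kappa^{-N/(2s)})$ and $\exp(-c\kappa^{-N/(2s)})$.

The critical dimension $N=4s$ contains the physical case of the half Laplacian on a slip plane. There we obtain the exponential law predicted by the theory of collective pinning.
\end{abstract}

\subjclass[2020]{82D25, 82C44, 74Q15, 60K37, 35R11.}
\keywords{Crystal dislocation, yield stress, collective pinning, fractional operators.}

\maketitle

\section{Introduction}

This paper concerns the smallest stress that sets the dislocations of a disordered crystal in motion when the pinning is weak.

At a macroscopic scale, the evolutive Peierls--Nabarro model is described by an effective Hamiltonian $\overline H(p,L)$, which gives the rate of plastic slip in terms of the dislocation density $p$ and of the stress $L$. It was constructed for periodic media by Monneau and Patrizi \cite{mp}, and by Patrizi and Valdinoci \cite{pv} for anisotropic operators of any order $2s\in(0,2)$. Without internal stresses, $\overline H$ obeys Orowan's law and is linear in $L$ near the origin \cite{mp2,pv}. An internal stress of zero mean is instead expected to produce a threshold, below which $\overline H$ vanishes. This is recorded as an open problem in \cite[Section 7]{dpv}. The threshold $L_c$ is the yield stress of the crystal, and one would like to know its size.
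\bigskip

For a random pinning force of small amplitude $\kappa$, an answer is predicted by the theory of collective pinning of Larkin and Ovchinnikov \cite{lo} and of Fukuyama, Lee and Rice \cite{fl,lr}; see \cite{mmzz} for arrays of dislocations. In dimension $N$ it reads
\begin{equation}\label{LO}
\kappa^2\int_{|k|\le1}\frac{dk}{(|k|^{2s}+L_c)^2}\approx1 .
\end{equation}
For $N<4s$ this gives a power of $\kappa$. In the critical dimension $N=4s$ it gives $L_c\approx e^{-c/\kappa^2}$. The physical Peierls--Nabarro model, for which $N=2$ and $s=1/2$, is exactly critical. For $N>4s$ and small $\kappa$, \eqref{LO} has no solution. Rare regions may still pin the system, an idea that we know from the work of Fisher \cite{fi}. Whether the weak pinning phase of the fully connected model survives above the critical dimension is asked in \cite{cbkr}.

In the mathematical literature, pinning by random obstacles is proved in \cite{dds,dst,djs}, the depinning transition is studied in \cite{bt}, and the Taylor scaling for dilute obstacles is established in \cite{cdo}. Closest to the present work, Fyodorov, Le Doussal, Rosso and Texier \cite{flrt} used the Kac--Rice formula to bound $L_c$ from above by the expected determinant of a random Schr\"odinger operator. They analyzed this determinant for a line. It is evaluated in \cite{fld,bbm} when the number of components of the displacement tends to infinity. We are not aware of a rigorous determination of the order of $L_c$ when $N\ge4s$, and this is our aim.
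\bigskip

We work on the lattice $\Z^N$. For $s\in(0,1]$ we set
$$\I[u](x):=\sum_{z\in\Z^N\setminus\{0\}}J(z)\,(u(x+z)-u(x)),$$
and we make the following assumptions:
\begin{itemize}
\item[(H1)] if $s<1$, then $J(z)=g(z/|z|)|z|^{-N-2s}$, with $g$ continuous, positive and even; if $s=1$, then $\I$ is the nearest neighbor Laplacian;
\item[(H2)] $W\in C^2(\R)$ is $1$-periodic and not constant, and it is normalized so that $|W'|,|W''|\le1$;
\item[(H3)] $\sigma=\I[\beta]$, where $\beta$ has period $R\in\mathbb N$ in each direction, and its values on a period cell are independent and uniform in $[0,1)$.
\end{itemize}
For $\kappa\in(0,1]$, $L\in\R$ and $p\in R^{-1}\Z^N$, the counterpart of the cell problem of \cite{mp,pv} is
\begin{equation}\label{cell}
\begin{cases}
\partial_\tau w=\I[w]+L-\kappa W'(w+p\cdot x)+\sigma&\text{in}\quad\R^+\times\Z^N\\
w(0,x)=0&\text{on}\quad\Z^N.
\end{cases}
\end{equation}
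We define
$$\overline H(p,L):=\lim_{\tau\to+\infty}\frac{w(\tau,x)}{\tau},\qquad L_c:=\sup\{L:\overline H(p,L)=0\}.$$
The function $u=w+\beta$ solves
\begin{equation}\label{FLR}
\partial_\tau u=\I[u]+L-\kappa W'(u-\beta+p\cdot x),
\end{equation}
so the internal stress acts as a random phase in the potential. For $s=1$ this is the Fukuyama--Lee--Rice model of charge density waves. Since $\beta-p\cdot x$ has the same law as $\beta$ modulo $1$, the law of $L_c$ does not depend on $p$, and we take $p=0$ from now on.

Our main result is the following.

\begin{thm}[Yield stress]\label{main}
Assume (H1)--(H3) and $N\ge4s$. There exist $c,C,\kappa_0>0$, depending only on $N,s,g$ and $W$, such that for every $\kappa\in(0,\kappa_0]$
\begin{equation}\label{upper}
\lim_{R\to+\infty}\PP\left(L_c\le\exp\big(-c\,\kappa^{-\frac N{2s}}\big)\right)=1,
\end{equation}
and, for every $t\ge1$,
\begin{equation}\label{lower}
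\liminf_{R\to+\infty}\PP\left(L_c\ge\exp\big(-Ct\,\kappa^{-\frac N{2s}}\big)\right)\ge1-e^{-t}.
\end{equation}
\end{thm}

Since $0\le L_c\le\kappa$, it follows that $\log(1/\E L_c)$ is of order $\kappa^{-N/(2s)}$ for all large $R$. For the half Laplacian in dimension two, and for the Laplacian in dimension four, the yield stress is therefore exponentially small in $\kappa^{-2}$, as \eqref{LO} predicts. Above the critical dimension the threshold does not vanish, although the pinning force is bounded and arbitrarily weak.

The upper bound is a consequence of a determinant estimate. Let $\Lambda:=(\Z/R\Z)^N$ and let $A$ be the matrix of $-\I$ on $\R^\Lambda$. For a symmetric matrix $H$, let $\detp H:=\det H$ if $H$ is positive definite and $\detp H:=0$ otherwise. We identify vectors with diagonal matrices.

\begin{thm}[Determinant estimate]\label{det}
Assume (H1) and $N\ge4s$. There exist $c,\kappa_0>0$ with the following property. Let $\kappa\in(0,\kappa_0]$, let $R$ be large depending on $\kappa$, and let $\mu:=R^{-3N/4}$. If $(b_x)_{x\in\Lambda}$ are independent, with mean zero and $|b_x|\le1$, then
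$$\E\,\detp(A+\mu+\kappa b)\le\det(A+\mu)\,\exp\left(|\Lambda|\,e^{-c\kappa^{-N/(2s)}}\right).$$
\end{thm}

We point out the limits of Theorem \ref{main}. It does not identify the constant in the exponent, and it does not cover $N<4s$. The proof uses the lattice and the uniform law of the phases, so the continuum equation of \cite{pv} with a general $\sigma$ is not treated.

The paper is organized as follows. In Section \ref{crit} we explain the strategy and describe the state of the system at the threshold. Section \ref{secup} deduces \eqref{upper} from Theorem \ref{det}. The latter is proved in Section \ref{secdet}, up to an estimate for a Green function, which is the subject of Section \ref{secgreen}. The lower bound \eqref{lower} is proved in Section \ref{seclow}.\subsection{Notations and basic facts}
We always assume $N\ge4s$ and set $\mu:=R^{-3N/4}$. We write $|\cdot|$ for the Euclidean norm and for the cardinality, $\|\cdot\|_q$ for the $\ell^q$ norm, and $\av_S$ for the average over a set $S$. The symbol $o(1)$ refers to $R\to+\infty$ with $\kappa$ fixed, and it is uniform in $\beta$. The constants $c,C$ do not depend on $\kappa$ and $R$. On $\Lambda$, the kernel $J$ is periodized and $|x-y|$ is the distance of the torus.

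The symbol of $A$ is comparable to $|k|^{2s}$ on $[-\pi,\pi]^N$. The heat kernel of $\I$ on $\Z^N$ is at most $C\min\{1,t^{-N/(2s)},t|x|^{-N-2s}\}$; this is classical for $s=1$, and for $s<1$ see \cite{bl}. Periodizing this bound and integrating it against $e^{-\mu t}$, we see that $G^0:=(A+\mu)^{-1}$ satisfies
\begin{equation}\label{G0}
G^0(x,y)\le C\,\Gamma(x-y)+\frac{C}{\mu|\Lambda|},\qquad\Gamma(x):=(1+|x|)^{2s-N}.
\end{equation}
Notice that $\mu|\Lambda|\to+\infty$.

For $Q\subset\Lambda$, $H_Q$ denotes the principal submatrix of $H$ indexed by $Q$. If $H=A+b$ and $H_Q$ is positive definite, the Feynman--Kac formula shows that the entries of $H_Q^{-1}$ are non-negative, convex and non-increasing in $b$, and non-decreasing in $Q$.

Finally, let $\nu$ be a probability measure with density $e^{-U}$ on a convex set, with $\nabla^2U\ge\mathrm{Id}$. We use the Brascamp--Lieb inequality \cite{brl},
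\begin{equation}\label{BL}
\mathrm{Var}_\nu f\le\E_\nu\langle\nabla f,(\nabla^2U)^{-1}\nabla f\rangle,
\end{equation}
and the concentration inequality \cite[Chapter 2]{le},
\begin{equation}\label{conc}
\nu(S_1)\,\nu(S_2)\le e^{-\mathrm{dist}(S_1,S_2)^2/4}.
\end{equation}
In particular, if $f$ is $\lambda$-Lipschitz on the support of $\nu$ and $\nu(f\le t_0)\ge1/2$, then $\nu(f\ge t_0+t)\le2e^{-t^2/(4\lambda^2)}$.

\section{The critical state}\label{crit}

Let us first describe the argument informally. On a cube of side $r\gg\kappa^{-1/(2s)}$, a pinning force of constant sign is stronger than the elastic force. Such a cube dissipates energy each time that it slips. It occurs with probability $e^{-Cr^N}$, and this gives \eqref{lower}.

For \eqref{upper} we must show that no other mechanism is much more efficient. We do so by proving that the Hessian of the energy is rarely close to being unstable, on cubes of exponentially large side. When $N>4s$, its Green function is comparable to $\Gamma$ at all points of such a cube. When $N=4s$ this cannot be expected, because each dyadic scale adds about $\kappa^2$ to the variance of the logarithm of the Green function. We control instead the Sobolev constant of the Hessian. The main point, Lemma \ref{key}, is that this constant governs the sensitivity of the Green function to the disorder.
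\medskip

We now turn to the proofs. Equation \eqref{FLR} satisfies the comparison principle and is invariant under the addition of integers. Its solutions have bounded oscillation in $x$, since $A$ is coercive on functions of zero mean. The existence of $\overline H$ follows by subadditivity.

For $L=0$ the energy has a minimizer, which is a subsolution for all $L\ge0$. The solution starting from it is non-decreasing in time. Either it converges to an equilibrium, or all its components advance by $1$ in finite time, in which case $\overline H>0$. Hence $L_c\in[0,\kappa]$ is the largest $L$ for which
\begin{equation}\label{equil}
Au+\kappa W'(u-\beta)=L
\end{equation}
has a solution. Moreover $L_c\ge L$ whenever \eqref{equil} has a supersolution.

We also consider
\begin{equation}\label{mass}
(A+\mu)v+\kappa W'(v-\beta)=0.
\end{equation}
Every supersolution of \eqref{mass} lies above the constant subsolution $-\kappa/\mu$. The gradient flow starting from this constant thus increases to a solution which lies below every supersolution. We call it the \emph{minimal solution} and denote it by $v$. The same construction applies if, at some sites, $\kappa W'$ is replaced by a constant in $[-\kappa,\kappa]$. Such monotonicity arguments are classical in depinning; see \cite{mi}.

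\begin{lem}[Critical state]\label{state}
The matrix $A+\mu+\kappa W''(v-\beta)$ is positive semidefinite, and
$$\max_x|L_c+\mu v(x)|=o(1).$$
In particular $L_c=\kappa\av_\Lambda W'(v-\beta)+o(1)$.
\end{lem}

\begin{proof}
If the lowest eigenvalue were negative, with eigenvector $\psi>0$, then $v-\ep\psi$ would be a supersolution for small $\ep>0$. This contradicts minimality.

Suppose that $\|Au\|_\infty\le2$. Since $N\ge4s$, the Fourier series of $u$ and the Cauchy--Schwarz inequality give
$$\mathrm{osc}\,u\le CR^{N/2}\sqrt{\log R}=o(1/\mu).$$
This applies to $v$, because $|\mu v|\le\kappa$, and to a solution $u$ of \eqref{equil} with $L=L_c$.

Now $v$ is a supersolution of \eqref{equil} with $L=\min(-\mu v)$, so that $-\mu v\le L_c+o(1)$. Conversely, let $k$ be the least integer such that $\mu(u+k)\ge-L_c$ on $\Lambda$. Then $u+k$ is a supersolution of \eqref{mass}, and therefore $\mu v\le\mu(u+k)\le-L_c+o(1)$. The last assertion follows by averaging \eqref{mass}.
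\end{proof}

\section{Proof of the upper bound in Theorem \ref{main}}\label{secup}

We show that \eqref{upper} follows from Theorem \ref{det}, by a version for random phases of the counting argument of \cite{flrt}. Let $\mathbb T:=\R/\Z$ and consider the $C^1$ map
$$\Psi:\mathbb T^\Lambda\to\mathbb T^\Lambda,\qquad\Psi(\gamma):=-\gamma-\kappa G^0W'(\gamma).$$
The solutions $u$ of \eqref{mass} correspond to the points of $\Psi^{-1}(\beta)$, through $\gamma=u-\beta$. The Jacobian of $\Psi$ is
$$\frac{|\det(A+\mu+\kappa W''(\gamma))|}{\det(A+\mu)}.$$
By the area formula and Lemma \ref{state}, for every $\lambda>0$,
$$\E\,e^{\lambda\sum_xW'(v_x-\beta_x)}\le\int_{\mathbb T^\Lambda}e^{\lambda\sum_xW'(\gamma_x)}\,\frac{\detp(A+\mu+\kappa W''(\gamma))}{\det(A+\mu)}\,d\gamma.$$
Under the product measure proportional to $e^{\lambda\sum_xW'(\gamma_x)}d\gamma$, the variables $W''(\gamma_x)$ have mean zero, because $W''e^{\lambda W'}$ is the derivative of a periodic function. Moreover $\int_{\mathbb T}e^{\lambda W'}\le e^{\lambda^2/2}$ by Hoeffding's lemma.

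Set $\Sigma:=e^{-c\kappa^{-N/(2s)}}$. By Theorem \ref{det}, the integral above is at most $e^{(\lambda^2/2+\Sigma)|\Lambda|}$. Choosing $\lambda=2\sqrt\Sigma$ we obtain
$$\PP\left(\av_\Lambda W'(v-\beta)\ge2\sqrt\Sigma\right)\le e^{-\Sigma|\Lambda|}.$$
Together with Lemma \ref{state}, this proves \eqref{upper}.

\section{Proof of Theorem \ref{det}}\label{secdet}

\noindent{\bf Step 1: Reduction to a log-concave law.}

Let $H^{(x)}$ be the matrix obtained from $H$ by deleting row and column $x$, and regard $\detp H$ as a function of the entry $H_{xx}$. It vanishes identically unless $H^{(x)}$ is positive definite, and in that case it has the form $\det H^{(x)}\,(H_{xx}-t)_+$. In particular it is convex in each diagonal entry.

Let $(a_x)$ be independent, with density proportional to $e^{-t^2/2}$ on $(-1,1)$. In the convex order, $b_x$ is dominated by a symmetric sign. A symmetric sign is in turn dominated by $a_x/\E|a_x|$, by Jensen's inequality conditionally on the sign of $a_x$. We replace the variables one at a time and multiply $\kappa$ by a constant. It then suffices to estimate
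$$Z(\kappa):=\frac{\E\,\detp H}{\det(A+\mu)},\qquad H:=A+\mu+\kappa a.$$

Let $\nu$ be the probability measure with density proportional to $e^{-|a|^2/2}\det H$ on the convex set
$$\Omega:=\{a\in(-1,1)^\Lambda:H\text{ is positive definite}\}.$$
It is translation invariant. Write $G:=H^{-1}$ and $G_Q:=H_Q^{-1}$. The Hessian of minus the logarithm of the density is $\mathrm{Id}+\kappa^2B$, where $B(x,y):=G(x,y)^2$. The matrix $B$ is positive definite by Schur's product theorem. Hence \eqref{BL} and \eqref{conc} hold for $\nu$, and for $\nu$ conditioned on any convex set.
\medskip

\noindent{\bf Step 2: The mean of the Green function.}

We claim that, for $Q\subset\Lambda$, $e\ge0$ and $x,y\in Q$,
\begin{equation}\label{mean}
\E_\nu\,(H_Q+e)^{-1}(x,y)\le G^0(x,y).
\end{equation}
Let $F:=(H_Q+e)^{-1}$ and $F^0:=(A_Q+\mu+e)^{-1}$. Then $F=F^0-\kappa F^0aF$, and $0\le F^0\le G^0$ entrywise. So it is enough to prove that $\E_\nu[a_xF(x,y)]\ge0$.

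Freeze all the variables except $a_x$. On $\Omega$, the Schur complement formula gives
$$\det H=k_1(\kappa a_x-t_1),\qquad F(x,y)=\frac{k_2}{\kappa a_x-t_2},$$
where $k_1,k_2\ge0$ and $t_1,t_2$ do not depend on $a_x$. Here $t_2\le t_1$, because $F(x,x)\le G(x,x)$. Thus $F(x,y)\detp H$, extended by zero, is a non-decreasing function of $a_x$. Since $a_x$ is centered, \eqref{mean} follows.
\medskip

\noindent{\bf Step 3: A higher moment.}

We have $\nabla G(0,0)=-\kappa B\delta_0$, where $\delta_0$ is the unit vector at $0$. Hence
$$\langle\nabla G(0,0),(\mathrm{Id}+\kappa^2B)^{-1}\nabla G(0,0)\rangle\le B(0,0)=G(0,0)^2.$$
Let $Y:=\min\{G(0,0),M\}$. Applying \eqref{BL} to $Y^{3/4}$ gives
$$\E_\nu Y^{3/2}\le(\E_\nu Y^{3/4})^2+\tfrac9{16}\,\E_\nu Y^{3/2}.$$
We let $M\to+\infty$ and use \eqref{mean} and \eqref{G0} to get
\begin{equation}\label{moment}
\E_\nu\,G(0,0)^{3/2}\le C.
\end{equation}

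\noindent{\bf Step 4: The derivative of $Z$.}

We have $Z(0)=1$ and
$$\det(A+\mu)\,Z'(\kappa)=\sum_x\E\big[a_x\det H^{(x)}\,1_\Omega\big].$$
Freeze again the variables other than $a_x$. If $H$ is positive definite for $a_x=-1$, then it is so for every $a_x$, and the integral in $a_x$ vanishes. Otherwise $1/G(x,x)\le2\kappa$ wherever $H$ is positive definite. Since $\det H^{(x)}=G(x,x)\det H$, H\"older's inequality and \eqref{moment} give
\begin{equation}\label{deriv}
\frac{Z'(\kappa)}{Z(\kappa)}\le|\Lambda|\,\E_\nu\Big[G(0,0)1_{\{G(0,0)\ge\frac1{2\kappa}\}}\Big]\le C|\Lambda|\,\nu\Big(G(0,0)\ge\frac1{2\kappa}\Big)^{1/3}.
\end{equation}

\noindent{\bf Step 5: Conclusion.}

We need the following result, whose proof is postponed to Section \ref{secgreen}.

\begin{prop}[Green function of a large cube]\label{green}
There exist $K_0,\ep,\kappa_0,\ell_0>0$ with the following property. Let $\kappa\le\kappa_0$, and let $\ell\ge\ell_0$ be a power of $2$ such that
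\begin{equation}\label{size}
\log\ell\le\ep\,\kappa^{-\frac N{2s}}.
\end{equation}
Let $Q:=[-\ell/2,\ell/2)^N\cap\Z^N$, and let $R$ be large depending only on $\ell$. Then, with $\nu$-probability at least $1-1/\ell$,
$$G_Q(0,0)\le2K_0\qquad\text{and}\qquad G_Q(0,z)\le\ell^{s/2}\,\Gamma(z)\quad\text{for all }z\in Q.$$
\end{prop}

The resolvent identity reads
$$G(0,0)=G_Q(0,0)+\sum_{z\in Q}\sum_{y\notin Q}G_Q(0,z)J(z-y)G(y,0).$$
For $y\notin Q$, \eqref{mean} and \eqref{G0} give $\E_\nu G(y,0)\le C\ell^{2s-N}\le C\ell^{-2s}$. If $d(z)\ge1$ denotes the distance from $z$ to the complement of $Q$, then
$$\sum_{z\in Q}\sum_{y\notin Q}\Gamma(z)J(z-y)\le C\sum_{z\in Q}\Gamma(z)d(z)^{-2s}\le C(1+\ell^{2s-1})\log\ell.$$
By Proposition \ref{green} and Markov's inequality,
$$\nu\big(G(0,0)\ge2K_0+1\big)\le\ell^{-1}+C\ell^{s/2}(\ell^{-2s}+\ell^{-1})\log\ell\le C\ell^{-s/4}.$$
We take the largest $\ell$ allowed by \eqref{size}. This $\ell$ is also admissible for every smaller value of $\kappa$. For small $\kappa$ we may therefore integrate \eqref{deriv} from $0$ to $\kappa$, and we find
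$$\log Z(\kappa)\le C|\Lambda|\,\ell^{-s/12}.$$
This proves Theorem \ref{det}.

\section{Proof of Proposition \ref{green}}\label{secgreen}

By \eqref{G0}, there is a constant $C_0$ such that $G^0(x,y)\le C_0\Gamma(x-y)$ on $Q\times Q$ for large $R$. For $e\in[0,\kappa]$ we set $F_e:=(H_Q+e)^{-1}$ and
$$\Sc_e(a):=\begin{cases}\displaystyle\max_{x,y\in Q}\frac{F_e(x,y)}{\Gamma(x-y)}&\text{if }N>4s,\\[3mm]
\|F_e\|_{\ell^{4/3}\to\ell^4}&\text{if }N=4s.\end{cases}$$
In both cases $\Sc_e$ is a norm of $F_e$ which bounds each entry and increases with the entries. It is therefore a convex function of $a\in\Omega$. When $N=4s$, duality shows that $\Sc_e$ is a Sobolev constant:
\begin{equation}\label{sob}
\Sc_e=\max_{f\ne0}\frac{\langle f,F_ef\rangle}{\|f\|_{4/3}^2}=\max_{\phi\ne0}\frac{\|\phi\|_4^2}{\langle\phi,(H_Q+e)\phi\rangle}.
\end{equation}

\begin{lem}[Self-improvement]\label{improve}
There exist $K_0,\theta>0$ such that the following holds for small $\ep,\kappa_0$ and large $\ell_0$. Let $\Delta:=\theta\kappa^{-N/(4s)}$, $e\in[0,\kappa]$ and $\Cc:=\{\Sc_e\le4K_0\}$.
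\begin{itemize}
\item[(i)] $\Sc_\kappa\le K_0$ on $\Omega$.
\item[(ii)] If $a,a'\in\Omega$, $\Sc_e(a)\le K_0$ and $|a-a'|\le\Delta$, then $\Sc_e(a')\le2K_0$.
\item[(iii)] Suppose that $\nu(\Cc)\ge1/2$, and let $\nu':=\nu(\,\cdot\,|\,\Cc)$. Then $\nu'(\Sc_e\le K_0)\ge1/2$. Moreover, with $\nu'$-probability at least $1-1/(2\ell)$, we have $F_e(0,z)\le\ell^{s/2}\Gamma(z)$ for all $z\in Q$.
\end{itemize}
\end{lem}

Let us first deduce Proposition \ref{green}. We claim that, for all $e\in[0,\kappa]$,
\begin{equation}\label{claim}
\nu(\Sc_e>2K_0)\le4e^{-\Delta^2/4}.
\end{equation}
By \eqref{size}, the right-hand side is at most $1/(2\ell)$ if $\ep$ is small. The claim holds for $e=\kappa$ by (i).

By the Neumann series, there is $\delta>0$, depending on $Q$ and $K_0$ only, such that $\Sc_e\le2K_0$ implies $\Sc_{e'}\le4K_0$ whenever $0\le e'\le e\le e'+\delta$. Suppose that \eqref{claim} holds for $e$. Then (iii) applies to $e'$ and gives $\nu(\Sc_{e'}\le K_0)\ge1/4$. Now (ii) and \eqref{conc} give \eqref{claim} for $e'$. We reach $e=0$ after finitely many steps, and Proposition \ref{green} follows from \eqref{claim} and (iii).

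It remains to prove Lemma \ref{improve}. We record two facts. Since $\kappa a+\kappa\ge0$, we have
\begin{equation}\label{start}
F_\kappa(x,y)\le C_0\Gamma(x-y).
\end{equation}
Under the assumption of (iii), \eqref{mean} gives $\E_{\nu'}F_e(x,y)\le2C_0\Gamma(x-y)$, and so
\begin{equation}\label{median}
\nu'\big(F_e(x,y)\le4C_0\Gamma(x-y)\big)\ge1/2.
\end{equation}

\subsection{Proof of Lemma \ref{improve} for $N>4s$}
Let $K_0:=5C_0$, so that (i) follows from \eqref{start}. We have
$$\Gamma(x-z)\Gamma(z-y)\le C\,\Gamma(x-y)\big(\Gamma(x-z)+\Gamma(z-y)\big).$$
For $r\ge1$ we also have $\sum_{|z|\le r}\Gamma(z)\le Cr^{2s}$ and, since $N>4s$, $\sum_{|z|>r}\Gamma(z)^2\le Cr^{4s-N}$.

Let $a,a'\in\Cc$. The resolvent identity and the bound $\|a-a'\|_\infty\le2$ give
$$|F_e(x,y)[a]-F_e(x,y)[a']|\le CK_0^2\,\kappa r^{2s}\big(1+r^{-N/2}|a-a'|\big)\Gamma(x-y).$$
We choose $r$ so that $\kappa r^{2s}$ is a small constant, and we set $\Delta:=r^{N/2}$. Then
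\begin{equation}\label{lip}
|F_e(x,y)[a]-F_e(x,y)[a']|\le C_0\Gamma(x-y)\qquad\text{if }a,a'\in\Cc,\ |a-a'|\le\Delta.
\end{equation}
If (ii) were false, there would be a point of the segment from $a$ to $a'$ where $\Sc_e=2K_0$, in contradiction with \eqref{lip}.

For (iii), we combine \eqref{median}, \eqref{lip} and \eqref{conc} to get
$$\nu'\big(F_e(x,y)>5C_0\Gamma(x-y)\big)\le2e^{-\Delta^2/4}.$$
By \eqref{size}, the sum of these probabilities over the $\ell^{2N}$ pairs $(x,y)$ is less than $1/2$ for small $\ep$. The last assertion of (iii) holds on all of $\Cc$, as soon as $\ell^{s/2}\ge4K_0$.

\subsection{Preliminary results for $N=4s$}
In this subsection we write $F=F_e$ and $\Sc=\Sc_e$. The first lemma is proved by a truncation argument, in the spirit of those used for Sobolev inequalities in \cite{bcls}.

\begin{lem}[Sensitivity of the Green function]\label{key}
Let $f_1,f_2\ge0$ be non-zero functions on $Q$, and let $m_{ij}:=\langle f_i,Ff_j\rangle$. Then
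$$|\nabla_a\log m_{12}|^2\le\kappa^2\Sc^2\left(1+\log\frac{m_{11}m_{22}}{m_{12}^2}\right).$$
\end{lem}

\begin{proof}
Let $u_i:=Ff_i>0$, so that $\nabla_am_{12}=-\kappa u_1u_2$. For $t>0$ let
$$\phi_t:=\min\{u_1/t,\,tu_2\}.$$
The off-diagonal entries of $H_Q+e$ are non-positive, so the minimum of two supersolutions is a supersolution. Thus $(H_Q+e)\phi_t\ge0$, and
$$\langle\phi_t,(H_Q+e)\phi_t\rangle\le\langle u_1/t,(H_Q+e)\phi_t\rangle=\langle f_1,\phi_t\rangle/t\le m_{12}.$$
Applying \eqref{sob} to $\phi_t$, to $u_1/t$ and to $tu_2$, we obtain
$$\|\phi_t\|_4^2\le\Sc\min\{m_{12},\,m_{11}t^{-2},\,m_{22}t^2\}.$$
At each site we have $\int_0^\infty\phi_t^4\,\frac{dt}t=\frac12u_1^2u_2^2$. Therefore
\begin{align*}
\tfrac12\|u_1u_2\|_2^2&\le\Sc^2\int_0^\infty\min\{m_{12},m_{11}t^{-2},m_{22}t^2\}^2\,\frac{dt}t\\
&=\tfrac12\,\Sc^2m_{12}^2\left(1+\log\frac{m_{11}m_{22}}{m_{12}^2}\right),
\end{align*}
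where we used $m_{12}^2\le m_{11}m_{22}$.
\end{proof}

Next we take a Whitney decomposition of $Q\times Q$. It is a partition into products $D\times D'$ of dyadic subcubes of the same side $r\ge1$, such that $cr\le1+|x-y|\le Cr$ on $D\times D'$, and such that each cube occurs in a bounded number of products. We call these products \emph{blocks}. There are at most $C\ell^N$ of them. Since $N=4s$, the function $\Gamma(x-y)$ is comparable to $|D|^{-1/2}$ on each block.

\begin{lem}[A criterion for the Sobolev inequality]\label{hls}
Suppose that, for every block and all $S\subset D$ and $S'\subset D'$,
\begin{equation}\label{weak}
\langle1_S,F1_{S'}\rangle\le K_1|D|^{-3/10}\big(|S||S'|\big)^{9/10}.
\end{equation}
Then $\Sc\le CK_1$.
\end{lem}

\begin{proof}
Let $S,S'\subset Q$ be arbitrary. By \eqref{weak}, the blocks with $|D|=\rho$ contribute to $\langle1_S,F1_{S'}\rangle$ at most
$$K_1\rho^{-3/10}\sum|S\cap D|^{9/10}|S'\cap D'|^{9/10}.$$
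By H\"older's inequality and $|S'\cap D'|\le\rho$, this is at most
$$CK_1|S|^{9/10}\min\big\{\rho^{1/10}|S'|^{1/2},\ \rho^{-3/10}|S'|^{9/10}\big\}.$$
Summing over the dyadic values of $\rho$ we find
$$\langle1_S,F1_{S'}\rangle\le CK_1|S|^{9/10}|S'|^{3/5}.$$

Given $f\ge0$, let $S_k:=\{f>2^k\}$ and $n_k:=2^k|S_k|^{3/4}$ for $k\in\Z$. Then $f\le\sum_k2^{k+1}1_{S_k}$ and $\sum_kn_k^{4/3}\le C\|f\|_{4/3}^{4/3}$. By the symmetry of $F$,
$$\langle f,Ff\rangle\le CK_1\sum_{k\ge j}2^{-(k-j)/5}\,n_k^{6/5}n_j^{4/5}\le CK_1\sum_kn_k^2\le CK_1\|f\|_{4/3}^2.$$
The conclusion follows from \eqref{sob}.
\end{proof}

\subsection{Proof of Lemma \ref{improve} for $N=4s$}
The constant $K_0$ is chosen in Step 4. Until then we keep track of the dependence on it: the constants $C_1,C_2$ and $K_1$ depend only on $N$, $s$ and $C_0$, while $\overline C$ denotes constants that may depend on $K_0$. We work under the assumption of (iii).
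\medskip

\noindent{\bf Step 1: Lipschitz bounds.}

Fix a block $D\times D'$. For non-empty $S\subset D$ and $S'\subset D'$, let
$$Y_{S,S'}:=\log_+\frac{|D|^{1/2}\langle1_S,F1_{S'}\rangle}{|S||S'|},\qquad t_{S,S'}:=1+\log\frac{|D|^2}{|S||S'|}\ge1.$$
We apply Lemma \ref{key} with $f_1=1_S$ and $f_2=1_{S'}$. On $\Cc$, \eqref{sob} gives $m_{11}\le4K_0|S|^{3/2}$ and $m_{22}\le4K_0|S'|^{3/2}$. At the points of $\Cc$ where $Y_{S,S'}>0$ we thus have
$$\frac{m_{11}m_{22}}{m_{12}^2}\le\frac{16K_0^2|D|}{(|S||S'|)^{1/2}}.$$
Since $\Cc$ is convex, we conclude that
\begin{equation}\label{lipY}
Y_{S,S'}\text{ is Lipschitz on $\Cc$ with constant }\overline C\kappa\sqrt{t_{S,S'}}.
\end{equation}

\noindent{\bf Step 2: Moments of the entries.}

Let $Y_{xy}:=Y_{\{x\},\{y\}}$ for $(x,y)\in D\times D'$. By \eqref{lipY} and \eqref{size}, the square of its Lipschitz constant is at most $\overline C\kappa^2\log\ell\le\overline C\ep$. By \eqref{median}, we have $\nu'(Y_{xy}\le C_1)\ge1/2$. Hence
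\begin{equation}\label{tail}
\nu'(Y_{xy}\ge C_1+t)\le2e^{-t^2/(\overline C\ep)}\qquad\text{for all }t>0.
\end{equation}
For $\ep$ small depending on $K_0$, this gives $\E_{\nu'}e^{20Y_{xy}}\le2e^{20C_1}$.

We also apply \eqref{tail} with $t=\frac s2\log\ell-C$, and we sum over the $\ell^N$ pairs $(0,z)$. For large $\ell_0$ this proves the last assertion of (iii).
\medskip

\noindent{\bf Step 3: Concentration in a block.}

By Step 2 and Markov's inequality, with $\nu'$-probability at least $1/2$ we have
$$\av_{D\times D'}e^{20Y_{xy}}\le4e^{20C_1}.$$
On this event, H\"older's inequality gives $Y_{S,S'}\le C_2+t_{S,S'}/20$ for all $S,S'$. In other words, the function
$$X:=\max_{S,S'}\frac{Y_{S,S'}-C_2}{t_{S,S'}}$$
satisfies $\nu'(X\le1/20)\ge1/2$. By \eqref{lipY}, $X$ is $\overline C\kappa$-Lipschitz on $\Cc$, with no logarithmic factor. Therefore
$$\nu'(X>1/10)\le2e^{-1/(\overline C\kappa^2)}.$$
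The number of blocks is at most $Ce^{N\ep/\kappa^2}$. So, for small $\ep$ and $\kappa_0$, with $\nu'$-probability at least $1/2$ we have $X\le1/10$ in every block. This is exactly \eqref{weak}, with $K_1:=e^{C_2+1/10}$.
\medskip

\noindent{\bf Step 4: Conclusion.}

Increasing $K_1$ if necessary, we see from \eqref{start} that $F_\kappa$ satisfies \eqref{weak} too. We now set $K_0:=CK_1$, with the constant of Lemma \ref{hls}, and only then we fix $\ep,\kappa_0$ and $\ell_0$. This proves (i) and (iii).

Finally, \eqref{sob} and the Cauchy--Schwarz inequality show that $1/\Sc_e$ is a $\kappa$-Lipschitz function of $a$. Hence (ii) holds with $\theta:=1/(2K_0)$. The proofs of Lemma \ref{improve} and of Proposition \ref{green} are complete.

\section{Proof of the lower bound in Theorem \ref{main}}\label{seclow}

Let $w_*:=\max W'\in(0,1]$. Fix a non-negative $\phi_*\in C_c^\infty((0,1)^N)$ with $\int_{(0,1)^N}(1-\phi_*)^2\le w_*/64$. Let
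$$r:=\big\lceil(M/\kappa)^{1/(2s)}\big\rceil,$$
where $M$ is a large constant. For a cube $q$ of side $r$, let $\phi$ be the corresponding translate of $\phi_*(\cdot/r)$. Since $\langle\phi,A\phi\rangle\le Cr^{N-2s}$, we can fix $M$ so that
\begin{equation}\label{cutoff}
\langle\phi,A\phi\rangle+\kappa\sum_q(1-\phi)^2\le\frac{\kappa w_*}{16}\,|q|.
\end{equation}

We fix disjoint cubes $q_1,\dots,q_n$ of side $r$ which cover at least half of $\Lambda$. We say that $q_j$ is \emph{coherent} if the minimal solution $v$ satisfies
$$\av_{q_j}W'(v-\beta)\ge w_*/2.$$
Let $\rho$ be the fraction of the $n$ cubes which are coherent.

\begin{lem}[Coherent cubes dissipate]\label{diss}
We have $L_c\ge\kappa w_*\rho/8-o(1)$.
\end{lem}

\begin{lem}[Density of coherent cubes]\label{dens}
For every $\eta\in(0,1/4]$,
$$\liminf_{R\to+\infty}\PP\left(\rho\ge\tfrac14(\eta w_*)^{r^N}\right)\ge1-C\eta.$$
\end{lem}

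Since $r^N\le C\kappa^{-N/(2s)}$, estimate \eqref{lower} follows from these two lemmata, with $\eta=ce^{-t}$.

\subsection{Proof of Lemma \ref{diss}}
Let $U$ solve
$$\dot U=-(A+\mu)U-\kappa W'(U-\beta),\qquad U(0)=v-1.$$
The function $v-1$ is a subsolution of \eqref{mass}, so $\dot U\ge0$ and $U\le v$. By the minimality of $v$ we have $U(\infty)=v$. Let $D_x:=\int_0^\infty\dot U_x^2\,dt$. The energy identity and Lemma \ref{state} give
\begin{equation}\label{total}
\sum_{x\in\Lambda}D_x=\frac\mu2\sum_{x\in\Lambda}\big((v_x-1)^2-v_x^2\big)=|\Lambda|\,(L_c+o(1)).
\end{equation}

Fix one of the cubes and call it $q$. Let $h(t)$ be the harmonic extension to $q$ of the values of $U(t)$ outside $q$, that is
$$(A_qh)_x=\sum_{y\notin q}J(x-y)U_y\qquad\text{for }x\in q.$$
Let $Y:=h-U$ on $q$. Then
\begin{equation}\label{lag}
A_qY=\dot U+\mu U+\kappa W'(U-\beta)\qquad\text{on }q.
\end{equation}
Moreover $A_q\dot h\ge0$, $h(\infty)=h(0)+1$ and $Y(\infty)=Y(0)$. We multiply \eqref{lag} by $\dot U=\dot h-\dot Y$ and integrate in time. By the periodicity of $W$,
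\begin{equation}\label{work}
\sum_qD_x+\mu\sum_q\Big(v-\frac12\Big)=\int_0^\infty\langle Y,A_q\dot h\rangle\,dt.
\end{equation}

Both $h(t)-h(\infty)$ and $U(t)-v$ take values in $[-1,0]$, so $Y(t)-Y(\infty)\ge-1$. By \eqref{lag}, we also have $A_q(Y(t)-Y(\infty))\ge-2\kappa-\mu\ge-3\kappa$ for large $R$. Hence $(A_q+\kappa)(Y(t)-Y(\infty))\ge-4\kappa$, and therefore
$$Y(t)\ge Y(\infty)-4\zeta,\qquad\zeta:=\kappa(A_q+\kappa)^{-1}1.$$
This lower bound does not depend on time, and $A_q\dot h\ge0$. So the right-hand side of \eqref{work} is at least
$$\langle Y(\infty)-4\zeta,A_q1\rangle=\sum_q\big(\mu v+\kappa W'(v-\beta)\big)-4\kappa\sum_q(1-\zeta).$$
The quantity $\kappa\sum_q(1-\zeta)$ is the minimum of the left-hand side of \eqref{cutoff} over all functions $\phi$ supported in $q$. We conclude that
$$\sum_qD_x\ge\kappa\sum_qW'(v-\beta)-\frac{\kappa w_*}4|q|.$$
For a coherent cube this is at least $\kappa w_*|q|/4$. Summing over the coherent cubes and using \eqref{total}, we obtain the lemma.

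\subsection{Proof of Lemma \ref{dens}}\mbox{}\medskip

\noindent{\bf Step 1: The mean response to a force.}

Consider two versions of \eqref{mass} in which, on the same set of sites, $\kappa W'$ is replaced by constants. Suppose that the constants are $f$ in the first version and $f+f'$ in the second, where $f'\ge0$ vanishes outside that set. Let $v_1\ge v_2$ be the minimal solutions. Then
\begin{equation}\label{tilt}
\E(v_1-v_2)=G^0f'.
\end{equation}
Indeed, with $\chi:=G^0f'$, the function $v_2+\chi$ is the minimal solution of the first version for the phases $\beta+\chi$. These have the same law as $\beta$ modulo $1$. This is the statistical tilt symmetry of the physics literature; see \cite{dehp} for its use in the study of ground states.
\medskip

\noindent{\bf Step 2: Forcing a cube to be coherent.}

Let $\overline v^j$ and $\underline v^j$ be the minimal solutions obtained by replacing $\kappa W'$ on $q_j$ with $(1-\eta)\kappa w_*$ and with $\kappa w_*$, respectively. They depend only on the phases outside $q_j$, and $\underline v^j\le v$. By \eqref{tilt} and \eqref{G0}, the non-negative variable $g_j:=\av_{q_j}(\overline v^j-\underline v^j)$ satisfies
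$$\E g_j\le C\eta\kappa w_*r^{2s}\le C\eta w_*.$$

Let $\gamma_*$ be a maximum point of $W'$. Let $\psi$ be the tent function on $\mathbb T$ of height $1$, supported in $[\gamma_*-\eta w_*,\gamma_*+\eta w_*]$. On this interval $W'\ge(1-\eta)w_*$. We set
$$\Phi_j:=\prod_{x\in q_j}\psi(\overline v^j_x-\beta_x)\in[0,1].$$
Conditionally on the phases outside $q_j$, the mean of $\Phi_j$ is $p_0:=(\eta w_*)^{r^N}$.

If $\Phi_j>0$, then $\overline v^j$ is a supersolution of \eqref{mass}. In this case $\underline v^j\le v\le\overline v^j$, and so
$$\av_{q_j}W'(v-\beta)\ge(1-\eta)w_*-g_j.$$
Thus $q_j$ is coherent if $\Phi_j>0$ and $g_j\le w_*/4$. It follows that
\begin{equation}\label{rho}
\rho\ge\frac1n\sum_j\Phi_j-\frac1n\sum_j\Phi_j1_{\{g_j>w_*/4\}}.
\end{equation}
The last term has mean at most $C\eta p_0$. It therefore exceeds $p_0/4$ with probability at most $C\eta$.
\medskip

\noindent{\bf Step 3: A law of large numbers.}

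Let $j\ne k$. In the problem which defines $\overline v^k$, we further replace $\kappa W'$ on $q_j$ by $-\kappa$, or by $\kappa$. The two minimal solutions so obtained enclose $\overline v^k$, and they do not depend on the phases in $q_j$. By \eqref{tilt}, their difference has mean $2\kappa G^01_{q_j}$.

Let $\widetilde\Phi_k$ be defined like $\Phi_k$, with one of these two solutions in place of $\overline v^k$. Then
$$\E\big[(\Phi_j-p_0)(\widetilde\Phi_k-p_0)\big]=0,\qquad\E|\Phi_k-\widetilde\Phi_k|\le\frac{2\kappa}{\eta w_*}\langle1_{q_k},G^01_{q_j}\rangle.$$
Since $G^01=1/\mu$, we obtain
$$\mathrm{Var}\Big(\frac1n\sum_j\Phi_j\Big)\le\frac1n+\frac{2\kappa r^N}{\eta w_*\,\mu n}.$$
The right-hand side tends to $0$, because $\mu|\Lambda|\to+\infty$. Hence the first term on the right-hand side of \eqref{rho} is at least $p_0/2$ with probability tending to $1$. This proves Lemma \ref{dens} and completes the proof of Theorem \ref{main}.

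\end{document}
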